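\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{claim}[prop]{Claim}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Hess}{{\rm Hess}\,}
\newcommand{\re}{{\rm Re}\,}
\begin{document}
\title{Holomorphic spectrum of tangent cones for conic K\"ahler-Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Cheeger and Colding [CC1], [CC2] showed that each blow-up of a non-collapsed limit of manifolds with a lower Ricci bound is a metric cone, and used these tangent cones to stratify the singular set. Tian and Wang [TW] established the corresponding theory for K\"ahler metrics with cone singularities.

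To state their result, let $D=\sum_{j=1}^kD_j$ be a simple normal crossing divisor in a compact K\"ahler manifold $M^n$. A conic K\"ahler-Einstein metric is a K\"ahler metric on $M\setminus D$ which is locally equivalent to a product of flat cones, with angle $2\pi\beta_j\in(0,2\pi)$ along $D_j$, and which solves
$$\Ric(\omega)\,=\,t\,\omega+2\pi\sum_{j=1}^k(1-\beta_j)[D_j].$$
Write $\mathcal M(n,k,\delta,V)$ for the class of such metrics with $\delta\le t\le\delta^{-1}$ and $\int_M\omega^n\ge V$. Neither the angles nor the degrees of the $D_j$ are restricted. In a limit space, $\mathcal S_m$ denotes the set of points at which no tangent cone splits off $\R^{m+1}$.

\begin{thm}[{[TW]}]\label{TW}
Let $X$ be a Gromov-Hausdorff limit of metrics in $\mathcal M(n,k,\delta,V)$. Its tangent cones are metric cones, its singular set is $\mathcal S_{2n-2}$, and $\mathcal S_{2m+1}=\mathcal S_{2m}$ has Hausdorff dimension at most $2m$.
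\end{thm}

This theorem does not compare the different tangent cones at one point. In the Riemannian case they can have different topology and Euclidean factors of different dimensions [CN]. In the K\"ahler case, Donaldson and Sun [DS] proved that the tangent cone is unique for polarized K\"ahler-Einstein limits. Their first step is the rigidity of the following invariant.

\begin{defi}\label{def}
A function on a ball in a limit of K\"ahler spaces $M_i$ is holomorphic if, on every smaller ball, it is an $L^2$-limit of functions $f_i$ on $M_i$ with $\|\db f_i\|_{L^2}\to0$. For a tangent cone $W$, regarded as a limit of rescalings of the $M_i$, let $\cP(W)$ be the algebra spanned by the homogeneous holomorphic functions. Their degrees $0=d_1(W)<d_2(W)\le\cdots$, repeated according to multiplicity, form the holomorphic spectrum of $W$.
\end{defi}

For smooth manifolds with two-sided Ricci bounds and no polarization, Liu and Sz\'ekelyhidi [LS2] proved the rigidity of the spectrum, and Dai and Liu [DL] recently proved uniqueness of tangent cones. Karmakar [Ka] proved uniqueness for conic metrics whose $\beta_j$ lie in a fixed finite set of rational numbers. The rigidity in [DS] and [LS2] comes from the fact that the degrees on a Ricci-flat cone are algebraic numbers. This argument is not available in $\mathcal M(n,k,\delta,V)$, where the angles are arbitrary and the currents $(1-\beta_j)[D_j]$ may converge to a diffuse current. We prove that the spectrum is rigid all the same, under the hypotheses of Theorem \ref{TW} alone.

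\begin{thm}\label{main}
Let $X$ be a Gromov-Hausdorff limit of metrics in $\mathcal M(n,k,\delta,V)$, and let $p\in X$ have volume density $\theta$. Then:

\noindent
i) for every tangent cone $W$ at $p$, the algebra $\cP(W)$ is a finitely generated domain, and $\#\{l\,|\,d_l(W)\le\lambda\}\sim\theta\lambda^n/n!$ as $\lambda\to\infty$;

\noindent
ii) all tangent cones at $p$ have the same holomorphic spectrum, multiplicities included;

\noindent
iii) there is an integer $m(p)$ such that every tangent cone at $p$ is isometric to the product of $\C^{m(p)}$ and a cone containing no line.

The same holds for any non-collapsed pointed limit of complete K\"ahler manifolds with $\Ric\ge0$.
\end{thm}

By iii), a single tangent cone determines the stratum of $p$. An identity of this kind is remarked on in [N, \S2.2] for smooth K\"ahler sequences, with a reference to [LS1], whose main theorems concern the singular set as a whole.

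The natural statement to hope for is that the tangent cone itself is unique. This is false, even up to homeomorphism.

\begin{thm}\label{example}
For some $\delta,V>0$ there is a sequence in $\mathcal M(3,1,\delta,V)$, consisting of metrics on $\PP^3$ which are conic along smooth surfaces, whose limit has a point with one tangent cone homeomorphic to $\C^3$ and another homeomorphic to $\C\times(\C^2/\pm1)$. This limit is also a limit of smooth K\"ahler metrics on $\PP^3$ with $\Ric\ge\delta\omega$.
\end{thm}

Non-isometric tangent cones of K\"ahler spaces with a lower Ricci bound were constructed in [Ka] and, at infinity, by Dai and Zhang [DZ]. In those examples the cones are the same graded variety. The angles in Theorem \ref{example} tend to $2\pi$. We do not decide whether uniqueness holds for real angles bounded away from $2\pi$, and we do not treat negative lower Ricci bounds.

The smooth approximations of a conic metric have a Ricci bound which depends on that metric, so the function theory of [LS2] and [DL] cannot be quoted. We develop what is needed in Sections 2--4. Almost plurisubharmonic weights were used in [LS2] and [DL], and the Koszul iteration in Lemma \ref{lift} is due to Dai and Liu [DL, \S2]. The main new step is the comparison between distant scales in Section 5. It uses Berndtsson's convexity theorem [B1] in the manner of [BL], and is an analytic counterpart of the minimization of normalized volume by the Reeb valuation [LX]. Both theorems are proved in Section 6.

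\section{Basic estimates}

We normalize $\omega=\ddb|z|^2$ on Euclidean $\C^n$ and write $\mu$ for volume. Let $\mathcal K$ be the scale-invariant class of compact conic K\"ahler-Einstein manifolds with $t>0$ and complete K\"ahler manifolds with $\Ric\ge0$. A \emph{limit space} is a pointed limit of $(M_i,p_i)$, with $M_i\in\mathcal K$ and $\mu(B_{p_i}(1))$ bounded below. By volume comparison this covers the spaces in Theorem \ref{main}.

Limits are taken along non-principal ultrafilters on countable sets, and ``for large $i$'' is meant in this sense. The ultrafilter defining $X$ is fixed throughout. An iterated limit is a limit along the product ultrafilter, so limits of limit spaces are limit spaces. A \emph{limit cone} $W$ is a limit space which is a metric cone with vertex at the base point $o$. We write $r=d(o,\cdot)$ and $Y=\{r=1\}$. We denote by $\nu$ the normalized volume of $Y$ and by $\theta$ the density at $o$. Balls about the base point are denoted $B_R$, and $\Psi(\epsilon)$ is a quantity tending to zero with $\epsilon$.

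Members of $\mathcal K$ are non-collapsed ${\rm RCD}(0,2n)$ spaces [dBS]. Hence so are limit spaces, and volumes converge [DG]. We use the following standard facts.

\noindent
a) The local Sobolev, Poincar\'e and mean value inequalities hold. So do the gradient estimate for $\Delta u={\rm const}$ [J] and the Bochner inequality with Hessian term [Gi], and there are cut-off functions with bounded Laplacian [MN]. Since $D$ has zero capacity, bounded $W^{1,2}$ quantities can be integrated by parts [TW, \S2].

\noindent
b) The Rellich theorem holds along a convergent sequence, and Lipschitz functions on the limit are $W^{1,2}$-limits of uniformly Lipschitz functions. Bounded solutions of $\Delta u={\rm const}$ converge locally uniformly and in $W^{1,2}_{loc}$. Every solution on a ball in the limit arises in this way on each smaller ball [AH].

\noindent
c) A harmonic function on $B_R\subset W$ is an orthogonal sum of homogeneous harmonic functions. The degrees are discrete and have finite multiplicity. Those of degree one are the linear functions on the Euclidean factor [Ke].

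If $(M_i,p_i)\to W$, then b) gives functions $h_i\to r^2$, on balls of radii tending to infinity, with $\Delta h_i=4n$. The Bochner inequality for $|\nabla h_i|^2-4h_i$ yields
\begin{equation}\label{hess}
\Hess h_i-2g_i\to0\quad\text{in }L^2_{loc}.
\end{equation}

Let $\eth=\db+\db^*$ act on $(0,*)$-forms on $M\setminus D$. Let $H^1$ be the completion of the compactly supported smooth forms in the norm $\|u\|_{L^2}+\|\eth u\|_{L^2}$.

\begin{lem}\label{dirac}
Let $M\in\mathcal K$. If $u,\eth u\in L^2$, then $u\in H^1$ and $\|\nabla u\|_{L^2}\le C\|\eth u\|_{L^2}$. If $u\in L^2(B_{R'})$ and $|\eth u|\le K|u|+b$ for constants $K,b$, then for $R<R'$
$$\sup_{B_R}|u|\,\le\,C\big(\|u\|_{L^2(B_{R'})}+b\big).$$
Here $C$ depends on $n,K,R,R'$ and the lower volume bound. The same holds for tuples of forms.
\end{lem}

\begin{proof}
The Weitzenb\"ock formula on $(0,*)$-forms involves only the Ricci curvature. It gives the gradient bound on $H^1$. If $\Ric\ge-\Lambda$, $u\in H^1_{loc}$ and $\varphi\ge0$ has compact support, it also gives
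$$\int\varphi|\nabla u|^2+|u|\langle\nabla|u|,\nabla\varphi\rangle\,\le\,C\int\varphi|\eth u|^2+|\nabla\varphi||u||\eth u|+\Lambda\varphi|u|^2.$$
Moser iteration with $\varphi=\chi^2\min(|u|+b,T)^{2a}$ proves the supremum bound for such $u$.

It remains to see that $\eth$ is essentially self-adjoint, which is standard when $D=\emptyset$. In the conic case, [Da, Proposition 1.1] gives smooth K\"ahler metrics $\omega_\epsilon\in[\omega]$ with bounded diameter and $\Ric\ge-\Lambda(M,\omega)$, converging smoothly to $\omega$ off $D$. For a test form $\phi$ on $M\setminus D$, solve $(\eth_\epsilon\pm\sqrt{-1})u_\epsilon=\phi$. By the first paragraph the $u_\epsilon$ are uniformly bounded. Their limit is a bounded solution of $(\eth\pm\sqrt{-1})u=\phi$. It lies in $H^1$ because $D$ has zero capacity. So both operators $\eth\pm\sqrt{-1}$ have dense range on $H^1$.
\end{proof}

\begin{lem}\label{gap}
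Let $(M_i,p_i)\to W$ and fix $R,m\ge1$. Let $\psi_i$ be uniformly bounded and uniformly Lipschitz on $B_R$, smooth off $D$, with $\ddb\psi_i\ge-\frac m2\omega_i$. Use the weight $e^{-mh_i-\psi_i}$ for norms and adjoints. For large $i$, every $(0,q)$-form $u\in H^1$ supported in $B_R$, $q\ge1$, satisfies
$$Q(u):=\|\db u\|^2+\|\db^*u\|^2\,\ge\,\tfrac m4\|u\|^2.$$
\end{lem}

\begin{proof}
We may assume that $u$ is smooth and vanishes near $D$. Put $\zeta=|u|$ and $E=|\ddb h_i-\omega_i|$. The Bochner-Kodaira inequality gives $Q(u)\ge\frac m2\|u\|^2-C\int E\zeta^2$. Lemma \ref{dirac} gives $\|\zeta\|^2_{W^{1,2}}\le C(Q(u)+\|u\|^2)$. Constants here may depend on $R,m$ and the bounds for $\psi_i$.

Multiply $\frac12\Delta|\nabla h_i|^2\ge|\Hess h_i|^2$ by $\zeta^2$ and integrate by parts. Since $|\nabla h_i|\le C$, we get $\|E\zeta\|_{L^2}\le C\|\zeta\|_{W^{1,2}}$. The H\"older and Sobolev inequalities now give, for some $\gamma(n)>0$ and every $\eta>0$,
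$$\int E\zeta^2\,\le\,\big(\eta+C\mu(\{E>\eta\}\cap B_R)^\gamma\big)\|\zeta\|^2_{W^{1,2}}.$$
By (\ref{hess}) the measure tends to zero.
\end{proof}

Consider a graded direct sum of bundles of $(0,q)$-forms on $B_R\subset M$, each with a Lipschitz weight. Let $\cD$ be an operator of degree one, equal to $\db$ plus a bounded endomorphism which is smooth off $D$. Assume that $\cD^2$ is an endomorphism of norm at most $\epsilon\le1$.

\begin{lem}\label{solve}
Suppose that $\|\cD v\|^2+\|\cD^*v\|^2\ge\kappa^2\|v\|^2$, with $\kappa\ge\frac12$, for all $v\in H^1$ of degree one supported in $B_R$. Let $\beta$ have degree one, with $\beta,\cD\beta\in L^2$. Then there is $v$ of degree one such that $u=\cD^*v$, $w=\cD v$ and $e=\beta-\cD u$ satisfy $e=\cD^*w$ and
$$\max(\kappa^2\|v\|,\kappa\|u\|,\kappa\|w\|)\le\|\beta\|,$$
$$\|e\|^2_{L^2(B_{R/2})}\le C(R^{-2}+\epsilon)\|\beta\|^2+C\|\beta\|\|\cD\beta\|,$$
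where $C$ is an absolute constant.
\end{lem}

\begin{proof}
Solve the Dirichlet problem $(\cD\cD^*+\cD^*\cD)v=\beta$ by the Riesz theorem. This gives the first bounds and $e=\cD^*w$. Put $P=\cD+\cD^*$. Then
\begin{equation}\label{system}
\begin{gathered}
Pv=u+w,\qquad P(u+w)=\beta+\cD^2v+\cD^{*2}v,\\
Pe=\cD\beta-\cD^2u+\cD^{*2}w.
\end{gathered}
\end{equation}
By Lemma \ref{dirac}, $u,w$ and then $e$ lie in $H^1_{loc}$. Take a cut-off function $\chi$ for $B_{R/2}\subset B_R$ with $|\nabla\chi|\le4/R$. Then
$$\|\chi e\|^2=\langle\cD(\chi^2e),w\rangle\le\big(\|\cD\beta\|+\epsilon\|u\|+8R^{-1}\|\chi e\|\big)\|w\|,$$
and the estimate for $e$ follows.
\end{proof}

\section{Holomorphic functions on cones}

Let $(M_i,p_i)$ converge to a limit cone $W$. The goal of this section is

\begin{prop}\label{functions}
There are finitely many homogeneous holomorphic functions of positive degree with no common zero on $Y$. Every element of $\cP(W)$ is a locally uniform limit of holomorphic functions on balls $B_{p_i}(R_i)\subset M_i$, with $R_i\to\infty$.
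\end{prop}

We begin with some remarks on Definition \ref{def}, valid on any limit space. Suppose that $f_i$ is bounded in $L^2$ and $\db f_i\to0$ in $L^2$. Since $\Delta f_i=-4\db^*\db f_i$, the Caccioppoli inequality shows that $f_i$ converges locally to a harmonic function $f$. It also shows that $f_i$ differs from any harmonic approximation of $f$ by $o(1)$ in $W^{1,2}_{loc}$.

For an arbitrary harmonic $f$ with harmonic approximations $f_i$, the measure $\mathcal E_f=\lim|\db f_i|^2\mu$ does not depend on the approximation. Thus $f$ is holomorphic if and only if $\mathcal E_f=0$. In that case $\eth\db f_i=0$ and Lemma \ref{dirac} give $\db f_i\to0$ locally uniformly and $\nabla\db f_i\to0$ in $L^2_{loc}$.

It follows that holomorphic functions are closed under products, composition with holomorphic maps, and limits, also when the limit space varies. They satisfy $\langle\nabla f,\nabla f\rangle=0$ for the complex bilinear pairing, so $\log(|f|^2+\tau)$ is subharmonic for $\tau>0$. By the weak Harnack inequality, a non-zero element of $\cP(W)$ vanishes only on a null set. Hence $\cP(W)$ is a domain.

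\begin{lem}\label{dilate}
Dilations of $W$ preserve holomorphic functions. The homogeneous components of a holomorphic function on $B_R$ are holomorphic on $W$. The map $f\mapsto\re f$ is a bijection from the degree one part of $\cP(W)$ to the real linear functions.
\end{lem}

\begin{proof}
Let $f$ be harmonic, with harmonic approximations $f_i$, and put $Z_i=\frac12\nabla h_i$. By (\ref{hess}),
$$\db(Z_if_i)=\nabla_{Z_i}\db f_i+\db f_i+o(1)\quad\text{in }L^2_{loc}.$$
Let $\chi$ be a smooth compactly supported function of $r^2$. Pair the identity with $\chi(h_i)\db f_i$ and use ${\rm div}\,Z_i=2n$. On the left, we may replace $Z_if_i$ by a harmonic approximation of $r\partial_rf$: the difference tends to zero in $L^2$, and $\db^*\db f_i=0$. We obtain
$$2\,\re\int\chi\,d\mathcal E(r\partial_rf,f)=\int\big((2-2n)\chi-r\partial_r\chi\big)\,d\mathcal E_f,$$
where $\mathcal E(\cdot,\cdot)$ is the polarization of $\mathcal E_f$. So $s^{2n-2}\int\chi(s\,\cdot)\,d\mathcal E_{f(s\,\cdot)}$ is independent of $s$. This proves the first assertion. The lowest term of $f$ is a limit of $s^{-d}f(s\,\cdot)$ as $s\to0$. Subtracting it and repeating proves the second.

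If $u$ is linear, its harmonic approximations satisfy $\Hess u_i\to0$ in $L^2_{loc}$, by the Bochner inequality. Then $f_i=2g^{j\bar k}\partial_ju_i\,\partial_{\bar k}h_i$ has $\db f_i\to0$ in $L^2_{loc}$, by (\ref{hess}), and $\re f_i\to u$. The degree one component of the limit has real part $u$. Injectivity follows from $\langle\nabla f,\nabla f\rangle=0$.
\end{proof}

\begin{lem}\label{hormander}
Let $\psi_i\to\psi$ locally uniformly and satisfy the assumptions of Lemma \ref{gap} for every $R$. Put $\varphi=mr^2+\psi$. Let $f$ be holomorphic on a ball in $W$, and let $\zeta$ be Lipschitz with compact support in that ball. There is a holomorphic function $F$ on $W$ with
$$\int|\zeta f-F|^2e^{-\varphi}\,\le\,\frac4m\int|\nabla\zeta|^2|f|^2e^{-\varphi}.$$
\end{lem}

\begin{proof}
Approximate $\zeta$ and $f$ as in b). Apply Lemmas \ref{gap} and \ref{solve} with $\cD=\db$ and $\beta=\db(\zeta_if_i)$, letting $R\to\infty$ slowly with $i$. Then $\db(\zeta_if_i-u_i)\to0$ in $L^2_{loc}$. Take $F=\lim(\zeta_if_i-u_i)$.
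\end{proof}

The next lemma follows the scheme of [DL, \S2].

\begin{lem}\label{lift}
Let $f=(f_1,\dots,f_N)$ be homogeneous holomorphic functions of positive degree with no common zero on $Y$. For every $R_0$, the map $f$ is a uniform limit of holomorphic maps $B_{p_i}(R_0)\to\C^N$.
\end{lem}

\begin{proof}
Constants below depend only on $n,\theta$, the degrees and the bounds for $|f|$ on $Y$. We work on $M_i$ and denote the harmonic approximation again by $f$. Adjoin to the $(0,*)$-forms anticommuting variables $e_1,\dots,e_N$ of degree $-1$, and put
$$\partial_j=\partial/\partial e_j,\qquad\cD=\db+\sum f_j\partial_j.$$
On any fixed $B_R$ we have $\cD^2=O(\epsilon)$, where $\epsilon=\sup_{B_R}|\db f|\to0$. In this proof $\|\cdot\|$ is the supremum norm on $B_3$, and forms are bounded and measurable with bounded $\db$.

\begin{claim}\label{homotopy}
There is a constant $A$ such that, for large $i$, each $\beta$ of degree one on $B_3$ admits $V$ of degree zero with
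$$\|V\|\le A\|\beta\|,\qquad\|\beta-\cD V\|\le\tfrac14\|\beta\|+A\|\cD\beta\|.$$
\end{claim}

On $B_3\setminus B_1$ put $a=|f|^{-2}\sum\bar f_je_j$. Then $\cD a=1+\db a$ with $\db a$ bounded and nilpotent, and $b=a(\cD a)^{-1}$ satisfies $\cD b=1+O(\epsilon)$. Let $\chi$ be a Lipschitz cut-off function for $B_{3/2}\subset B_2$, and put $\beta'=(\chi+\db\chi\wedge b)\beta$. By the Leibniz rule, both
$$\beta-\cD\big((1-\chi)b\beta\big)-\beta'\quad\text{and}\quad\cD\beta'$$
are $O(\|\cD\beta\|+\epsilon\|\beta\|)$. The form $\beta'$ is supported in $B_2$, and we extend it by zero to a large ball $B_R$.

Give the coefficient of $e_I$ the weight $e^{-(m-|I|)h_i}$. As $|f|^2e^{-h_i}$ is bounded, $\sum f_j\partial_j$ has norm bounded independently of $R$ and $m$. In total degree one, all coefficients are forms of positive degree. So for a fixed large $m$, Lemma \ref{gap} gives the hypothesis of Lemma \ref{solve} with $\kappa=1$.

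Apply that lemma to $\beta'$. Then apply Lemma \ref{dirac} to (\ref{system}), first to $(v,u+w)$ on $B_5$ and then to $e$ on $B_4$. With $C$ independent of $R$, we get $\|u\|\le C\|\beta'\|$ and, for any $\eta\in(0,1)$,
$$\|\beta'-\cD u\|\le C(R^{-1}+\epsilon^{1/2}+\eta)\|\beta'\|+C\eta^{-1}\|\cD\beta'\|.$$
Choose $\eta$ small, $R$ large and then $i$ large. The claim holds with $V=(1-\chi)b\beta+u$.

Now let the coefficients be power series in $z\in\C^N$, with norm $\|\sum c_\alpha z^\alpha\|=\sum\|c_\alpha\|\rho^{|\alpha|}$. Sum the norms over the entries of a tuple. Claim \ref{homotopy} applies to each coefficient. For a tuple $U$ of degree zero, put
$$Q=\cD+\sum_k(U_k-z_k)\partial_k,\qquad\Xi_j=Q^2e_j=\db f_j+\cD U_j+\sum_k(U_k-z_k)\partial_kU_j.$$
As $Q$ is an odd derivation, $Q^2=\sum\Xi_k\partial_k$. Hence $Q\Xi_j=Q^2(Qe_j)=\sum\Xi_k\partial_kU_j$, and so
$$\|\cD\Xi\|\le C(\rho+\|U\|)\|\Xi\|.$$
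Let $V_j$ be given by the claim for $\Xi_j$, and replace $U$ by $U-V$. The new $\Xi$ has norm at most
$$\big(\tfrac14+C(\rho+\|U\|+\|\Xi\|)\big)\|\Xi\|.$$
Fix $\rho$ small and start from $U=0$, where $\|\Xi\|\le C\epsilon$. For large $i$ the error is halved at each step. In the limit $\Xi=0$ and $\|U\|\le C\epsilon$.

Let $F_j(x,z)=f_j(x)-z_j+u_j(x,z)$ be the part of $Qe_j$ free of the $e_k$. The corresponding part of $\Xi_j=0$ reads $\db F_j=\sum_kb_{jk}F_k$, with $(0,1)$-forms $b_{jk}$. Where $|f(x)|<\rho/2$, the equation $F(x,z)=0$ has a solution $z=G(x)=f(x)+O(\epsilon)$, by the contraction principle. Off $D$, the coefficients of $u$ lie in $W^{1,q}_{loc}$ for every finite $q$, with summable norms, and so does $G$. Differentiating $F(x,G(x))=0$ gives $(\partial_zF)\db G=0$. So $G$ is holomorphic. Being bounded, it extends across $D$.

This proves the lemma for some radius $s_0>0$ depending only on the constants listed at the start. Rescale the distances of $M_i$ by $s_0/R_0$, and the $f_j$ according to their degrees. The constants do not change, and the general case follows.
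\end{proof}

\begin{proof}[Proof of Proposition \ref{functions}]
The second assertion follows from the first and Lemma \ref{lift}, since any homogeneous function of positive degree can be added to the tuple. We prove the first for all limit cones, by downward induction on the dimension of the Euclidean factor. It suffices to find, for each $q\in Y$, a homogeneous holomorphic function of positive degree with $f(q)\ne0$. If $q$ lies in the Euclidean factor through $o$, use Lemma \ref{dilate}. This also starts the induction.

Otherwise the tangent cones at $q$ have a larger Euclidean factor, and Lemma \ref{lift} applies to them. So for some small $\rho$ there are uniformly bounded holomorphic maps $G_i$ on $B_{q_i}(3\rho)$, where $q_i\to q$, with $G_i(q_i)=0$ and $|G_i|\ge1$ outside $B_{q_i}(\rho)$. Let $0\le\chi\le1$ equal $1$ near $0$ and vanish on $[\frac12,\infty)$. For $0<\tau<\frac12$ consider
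$$n\,\chi(|G_i|^2)\log(|G_i|^2+\tau),$$
extended by zero. Add the analogous function at the dilated point $2q$, and call the sum $\psi_i$. By the gradient estimate, $\ddb\psi_i\ge-C\omega_i$ with $C$ independent of $\tau$.

Apply Lemma \ref{hormander} with $m$ large, $f=1$, and $\zeta$ a cut-off function for $B_q(\rho)\subset B_q(2\rho)$. The right-hand side does not depend on $\tau$. Letting $\tau\to0$, we get a holomorphic $F$ such that $|F-\zeta|^2|G|^{-2n}$ is integrable near $q$ and near $2q$, where $G$ is the limit of the respective maps. Since $G$ is Lipschitz and vanishes at these points, $F(q)=1$ and $F(2q)=0$. So some component of $F$ of positive degree is non-zero at $q$.
\end{proof}

\section{Counting holomorphic functions}

Let $W$ be a limit cone. Choose a homogeneous basis $s_k$ of $\cP(W)$, orthonormal in $L^2(Y,\nu)$, with $\deg s_k=d_k$. Put $N_W(\lambda)=\#\{k\,|\,d_k\le\lambda\}$.

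\begin{prop}\label{weyl}
We have $\sum_{d_k\le\lambda}|s_k|^2\le C(1+\lambda)^n$ on $Y$, and for almost every $y\in Y$,
$$\sum_{d_k\le\lambda}|s_k(y)|^2\,\sim\,\theta\lambda^n/n!\qquad(\lambda\to\infty).$$
In particular $N_W(\lambda)\sim\theta\lambda^n/n!$.
\end{prop}

Suppose that a limit cone is $\R^{2n}$. For linear $u,u'$, the functions $\langle J\nabla u_i,\nabla u_i'\rangle$ converge to constants, because the Hessians tend to zero. This identifies the cone with $\C^n$. Lemma \ref{lift} gives holomorphic maps $G_i\to z$, with bounded gradient and $\langle dG_i^a,dG_i^b\rangle\to\delta^{ab}$ in $L^1_{loc}$ for the Hermitian product. A smooth function $f$ is the $W^{1,2}_{loc}$-limit of $f\circ G_i$, so ``holomorphic'' has its usual meaning on this cone.

\begin{lem}\label{gauge}
Let $y$ be a regular point of $W$, let $\epsilon_j\to0$, and identify the limit of $(W,\epsilon_j^{-1}d,y)$ with $\C^n$. For every $R$ there are holomorphic functions $P_j$ on $B_y(R\epsilon_j)$ such that $\epsilon_j^{-2}(r^2-\re P_j)\to|z|^2$ uniformly.
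\end{lem}

\begin{proof}
Consider uniformly bounded functions $w_j=c_j\epsilon_j^{-2}(r^2-\re P_j)$ on a rescaled ball, with $P_j$ holomorphic and $c_j\to c$. They have constant Laplacian, so they converge locally uniformly to some $w$. By (\ref{hess}) their approximations $w_{ji}$ satisfy $\ddb w_{ji}-c_j\omega_{ji}\to0$ in $L^2_{loc}$ as $i\to\infty$, where $\omega_{ji}$ is the rescaled form. Pair this with the pull-back under $G_{ji}$ of a test form on $\C^n$, and integrate by parts. We get $\ddb w=c\,\ddb|z|^2$. Thus $w-c|z|^2$ is the real part of a holomorphic function. Composing that function with $G_j=\lim_iG_{ji}$ approximates it on smaller balls by holomorphic functions on $W$.

Let $E(\epsilon)=\inf_P\sup_{B_y(\epsilon)}|r^2-\re P|$, with $P$ holomorphic on $B_y(\epsilon)$. We claim that
$$E(\epsilon)\le\tfrac18E(2\epsilon)+C\epsilon^2$$
for small $\epsilon$. Otherwise there is a sequence with $c_j=\epsilon_j^2/E(\epsilon_j)\to0$ and $|w_j|\le9$ on $B_y(2\epsilon_j)$. The first paragraph then gives $E(\epsilon_j)\le o(1)E(\epsilon_j)$, which is absurd. Iteration yields $E(\epsilon)\le C\epsilon^2$. Now apply the first paragraph on $B_y(2R\epsilon_j)$ with $c_j=1$.
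\end{proof}

\begin{proof}[Proof of Proposition \ref{weyl}]
Let $b(x)$ be the supremum of $|F(x)|^2e^{-r(x)^2}$ over holomorphic $F$ with $\int_W|F|^2e^{-r^2}=1$. The function $u=|F|^2e^{-r^2}$ satisfies $\Delta u\ge-4nu$, so $b\le C$.

Let $y\in Y$ be a regular point of $W$, as almost every $y$ is. We show that $b(y/\epsilon)\to\pi^{-n}$ as $\epsilon\to0$. After dilation we work at $y$, with the measure $\epsilon^{-2n}e^{-r^2/\epsilon^2}\mu$. By Lemma \ref{gauge}, $f=e^{P/2\epsilon^2}$ satisfies $|f|^2e^{-r^2/\epsilon^2}\to e^{-|z|^2}$ on the rescaled ball of radius $2R$.

For normalized $F$, the quotient $F/f$ converges to a holomorphic function on a ball in $\C^n$. Hence $\lim b\le\pi^{-n}+\Psi(1/R)$. Conversely, apply Lemma \ref{hormander} to $f$, with $m=\epsilon^{-2}$ and $\zeta$ a cut-off function for $B_y(R\epsilon)\subset B_y(2R\epsilon)$. In the limit, $F-\zeta f$ has norm at most $\Psi(1/R)$. By the mean value inequality, $|F(y)/f(y)-1|\le\Psi(1/R)$. Hence $\lim b\ge\pi^{-n}-\Psi(1/R)$.

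By Lemma \ref{dilate}, the $s_k$ form an orthogonal basis of the holomorphic functions in $L^2(e^{-r^2}\mu)$. Their squared norms are $\theta\pi^n\Gamma(n+d_k)/(n-1)!$. Therefore
$$\sum_k|s_k(y)|^2(1+\tau)^{-n-d_k}=\frac{\theta\pi^n}{(n-1)!}\int_0^\infty b(\sqrt x\,y)\,e^{-\tau x}x^{n-1}dx.$$
The right-hand side is at most $C\tau^{-n}$, and is asymptotic to $\theta\tau^{-n}$ as $\tau\to0$ for regular $y$. Karamata's theorem and dominated convergence finish the proof.
\end{proof}

\begin{lem}\label{generate}
Let $x_1,\dots,x_N\in\cP(W)$ be homogeneous of positive degree, with $\sum|x_a|^2\ge c>0$ and $|\nabla x_a|\le K$ on $Y$. Then $\cP(W)$ is generated by the $x_a$ and the elements of degree at most $4NK^2/c$.
\end{lem}

\begin{proof}
Let $f\ne0$ be homogeneous of degree $d$ and orthogonal in $L^2(e^{-r^2}\mu)$ to the ideal $(x_1,\dots,x_N)$. Then $\bar x_af$ is orthogonal to all holomorphic functions. Lemma \ref{hormander}, applied to cut-offs of $\zeta=\bar x_a$, gives
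$$\int|x_af|^2e^{-r^2}\le4\int|\nabla x_a|^2|f|^2e^{-r^2}.$$
Integrating in $r$, we find $(d+n-1+\deg x_a)\int_Y|x_af|^2\le4K^2\int_Y|f|^2$. Summing over $a$ gives $d\le4NK^2/c$. So elements of higher degree lie in the ideal, and we conclude by induction on the degree.
\end{proof}

\section{Comparison of scales}

Fix a limit space $X$ and a point $p$ of density $\theta$. In this section $t,L$ are positive integers. Let $\mathcal H_t$ be the Hilbert space of square integrable holomorphic functions on $B_p(e^{-t})$, with the averaged $L^2$-norm. Write the singular values of the restriction $\mathcal H_t\to\mathcal H_{t+L}$, in decreasing order, as $e^{-L\sigma_k(t,L)}$. The mean value inequality gives $\sigma_k(t,L)\ge-C/L$. We shall prove that the decay over a long range of scales is controlled by the first scale.

\begin{prop}\label{compare}
For every $k$ and $\epsilon>0$, we have $\sigma_k(t,L)\le\sigma_k(t,1)+\epsilon$ whenever $t$ and $L$ are sufficiently large.
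\end{prop}

Let $\mathcal T$ be the set of spectra of the tangent cones at $p$, with the product topology.

\begin{lem}\label{onestep}
If $t_j\to\infty$ and $(X,e^{t_j}d,p)\to W$, then $\sigma_k(t_j,1)\to d_k(W)$. The set $\mathcal T$ is compact and connected. Moreover
\begin{equation}\label{horn}
\sum_{k\le m}\sigma_k(t,L)\,\ge\,\frac1L\sum_{l=0}^{L-1}\sum_{k\le m}\sigma_k(t+l,1).
\end{equation}
\end{lem}

\begin{proof}
On $W$, restriction from $B_1$ to $B_{1/e}$ has singular values $e^{-d_k}$. Approximating $s_1,\dots,s_k$ by Proposition \ref{functions} gives $\lim\sigma_k(t_j,1)\le d_k$. The first $k$ singular vectors converge locally uniformly in $B_1$. In the limit the norm on $B_1$ can only decrease, and the norm on $B_{1/e}$ is preserved. This gives the reverse inequality.

Rescaling a cone does not change its spectrum. So $\mathcal T$ is the cluster set of the sequence $(\sigma_k(t,1))_k$, each coordinate of this sequence is eventually bounded, and its increments tend to zero. Such a cluster set is compact and connected. Finally, (\ref{horn}) is Horn's inequality for the singular values of a product.
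\end{proof}

\begin{lem}\label{volume}
Let $(M_i,p_i)\to W$ and $L_i\to\infty$. For $1\le a\le N$, let $f_{a,i}$ be holomorphic on balls of radii tending to infinity. Suppose that they converge locally uniformly to homogeneous functions $g_a$ of positive degree, with $|g_a|\le1$ and no common zero on $Y$. Suppose also that, for some $w_a\ge0$,
$$\sup_{B_{p_i}(e^{-L_i})}|f_{a,i}|\,\le\,e^{-(w_a-o(1))L_i}.$$
Then for all $\tau>0$,
$$\mu\big(\{|g_a|\le e^{-\tau w_a}\text{ for all }a\}\big)\,\ge\,e^{-2n\tau}\mu(B_1).$$
\end{lem}

\begin{proof}
Fix a small $\eta>0$ and multiply all the functions by $1-\eta$. For a fixed large $R$ and large $i$, the sets
$$\Omega_\tau=\{x\in B_{p_i}(R)\,|\,|f_{a,i}(x)|<e^{-\tau w_a}\text{ for all }a\},\qquad\tau>-1,$$
are relatively compact in $B_{p_i}(R)$. We have $\Omega_0\supset B_{p_i}(1)$, and $\Omega_T\supset B_{p_i}(e^{-L_i})$ for $T=(1-\eta)L_i$. Let $K(\tau)$ be the supremum of $|f(p_i)|^2/\int_{\Omega_\tau}|f|^2d\mu$ over holomorphic $f$ on $\Omega_\tau$.

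The function $\log K$ is convex on $(-1,T)$. This is Berndtsson's theorem [B1], and we recall its deduction, as in [GZ], from the optimal extension theorem of [Ca], [ZZ]. That theorem concerns a submersion from a weakly pseudoconvex K\"ahler manifold to a disc $\Delta$, and a line bundle with a semipositive singular metric. It extends any $L^2$ canonical form with values in the bundle from the central fibre to the total space, multiplying the squared norm by at most the area of $\Delta$.

The set $\{(\zeta,x)\,|\,\zeta\in\Delta,\ x\in\Omega_{\re\zeta}\}$ is an analytic polyhedron in a K\"ahler manifold, so it is weakly pseudoconvex. The volume form $\mu$ is a metric on $K_{M_i}^{-1}$ whose curvature current is $\Ric(\omega_i)\ge0$. Extend an extremal function from the central fibre to a function $F$. Then average the logarithm of $|F(\zeta,p_i)|^2\le K(\re\zeta)\|F(\zeta,\cdot)\|^2$ over $\Delta$, and use Jensen's inequality. This gives the sub-mean value inequality for $\log K(\re\zeta)$. Since $K$ is increasing and right continuous, $\log K$ is convex.

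The mean value inequality gives $K(T)\le Ce^{2nL_i}$. A harmonic function on $B_1\subset W$ satisfies $|f(o)|^2\mu(B_1)\le\int_{B_1}|f|^2$, so $K(0)\le(1+o(1))/\mu(B_1)$. Testing with the constant function and using convexity, we get, for fixed $\tau$,
$$\mu(\Omega_\tau)^{-1}\le K(\tau)\le(1+o(1))\,e^{2n\tau/(1-\eta)}\mu(B_1)^{-1}.$$
Let $i\to\infty$ and then $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compare}]
Take $t_j,L_j\to\infty$, let $X_j=(X,e^{t_j}d,p)\to W$, and put $\lambda_k=\lim\sigma_k(t_j,L_j)\in[0,\infty]$. By Lemma \ref{onestep} we must show that $\lambda_k\le d_k(W)$.

\emph{Step 1.} The averages of the point masses at $(\sigma_k(t,1))_k$, for $t_j\le t<t_j+L_j$, converge to a probability measure $P$ on $\mathcal T$. By (\ref{horn}), $\sum_{k\le m}\lambda_k\ge\int\sum_{k\le m}d_k\,dP$. Every element of $\mathcal T$ satisfies $d_k\sim(n!k/\theta)^{1/n}$. So Fatou's lemma gives
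\begin{equation}\label{sum}
\sum_{k\le m}\lambda_k\,\ge\,(1-o(1))\sum_{k\le m}(n!k/\theta)^{1/n}\qquad(m\to\infty).
\end{equation}

\emph{Step 2.} Call a function on a ball of $X$ \emph{liftable} if it is a uniform limit of holomorphic functions on the corresponding balls of $M_i$. For $\lambda\ge0$, let $\mathcal B_\lambda\subset\cP(W)$ be the space of locally uniform limits of liftable functions $f_j$, defined on balls in $X_j$ of radii tending to infinity, such that
$$\sup_{B_p(e^{-L_j}/2)\subset X_j}|f_j|\le e^{-(\lambda-o(1))L_j}.$$
Proposition \ref{functions} gives $\mathcal B_0=\cP(W)$. If $\lambda_k\ge\lambda$, then every $k$-dimensional subspace of $\cP(W)$ meets $\mathcal B_\lambda$ non-trivially. To see this, approximate a basis by liftable functions, and apply the min-max principle and the mean value inequality. Let $\mathfrak b_\lambda$ be the graded space spanned by the lowest terms of elements of $\mathcal B_\lambda$. Its codimension satisfies
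\begin{equation}\label{codim}
\ell(\lambda):={\rm codim}\,\mathfrak b_\lambda\,\le\,{\rm codim}\,\mathcal B_\lambda\,\le\,\#\{k\,|\,\lambda_k<\lambda\}.
\end{equation}
For $\lambda>0$ the elements of $\mathcal B_\lambda$ vanish at $o$, so $\mathfrak b_\lambda$ contains no non-zero constant.

For $\tau>0$ and $y\in Y$ define
$$H_\tau(y)=\sup\frac{\lambda+\tau^{-1}\log|g(y)|}{\deg g}.$$
The supremum is over $\lambda\ge0$ and homogeneous $g\in\mathfrak b_\lambda$ of positive degree with $\sup_Y|g|=1$. The function $H_\tau$ is lower semicontinuous in $y$ and increasing in $\tau$.

\emph{Step 3.} We claim that
\begin{equation}\label{upper}
\int_Ye^{-2n\tau H_\tau}d\nu\,\ge\,e^{-2n\tau}.
\end{equation}
Take finitely many pairs $(w_a,g_a)$ occurring in the supremum. Include a tuple without common zero, with weight $0$. Each $g_a$ is a limit of $s^{-\deg g_a}\tilde g_a(s\,\cdot)$ as $s\to0$, for some $\tilde g_a\in\mathcal B_{w_a}$. Consider the manifolds $(M_i,s^{-1}e^{t_j}d)$ and let $i\to\infty$, $j\to\infty$, $s\to0$, in this order. The hypotheses of Lemma \ref{volume} hold with $L=L_j+1+\log s$, because $\log s=o(L_j)$ for fixed $s$. In polar coordinates, the set in that lemma is
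$$\Big\{r\le\min_a\exp\Big(-\frac{\tau w_a+\log|g_a(y)|}{\deg g_a}\Big)\Big\}.$$
Countably many pairs suffice to compute $H_\tau$, so (\ref{upper}) follows by dominated convergence.

\emph{Step 4.} We claim that, with $H_\tau^+=\max(H_\tau,0)$,
\begin{equation}\label{lower}
\int_Y(H_\tau^+)^{-n}d\nu\,\le\,1.
\end{equation}
Fix $\epsilon>0$ and $y$ with $H_\tau(y)<\infty$. Let $g\in\mathfrak b_\lambda$ be homogeneous, of norm one in $L^2(Y)$ and of degree $d\le\lambda/(H_\tau^+(y)+\epsilon)$. By the definition of $H_\tau$ and Proposition \ref{weyl},
$$|g(y)|^2\le C(1+d)^n\exp\Big(-\frac{2\tau\epsilon\lambda}{H_\tau^+(y)+\epsilon}\Big).$$
Choose the basis $s_k$ to contain a basis of $\mathfrak b_\lambda$. In the sum of $|s_k(y)|^2$ over this range of degrees, the terms from $\mathfrak b_\lambda$ contribute $o(1)$ as $\lambda\to\infty$. The sum of $|s_k|^2$ over all $s_k\notin\mathfrak b_\lambda$ has integral $\ell(\lambda)$. Proposition \ref{weyl} and Fatou's lemma therefore give
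$$\liminf_{\lambda\to\infty}\frac{n!\,\ell(\lambda)}{\theta\lambda^n}\,\ge\,A:=\int_Y(H_\tau^++\epsilon)^{-n}d\nu.$$
If $A>0$, then (\ref{codim}) gives $\lambda_k\le(1+o(1))(n!k/A\theta)^{1/n}$. By (\ref{sum}), $A\le1$. Let $\epsilon\to0$.

\emph{Step 5.} Put $H=\lim_{\tau\to0}H_\tau$. By (\ref{lower}) and monotone convergence, $H>0$ almost everywhere and $\int H^{-n}d\nu\le1$. By (\ref{upper}),
$$\int_Y\frac{1-e^{-2n\tau H}}{2n\tau}\,d\nu\le\frac{1-e^{-2n\tau}}{2n\tau},$$
and letting $\tau\to0$ gives $\int H\,d\nu\le1$. The equality case of Jensen's inequality forces $H=1$ almost everywhere. Then $H_\tau\ge1$ almost everywhere, and (\ref{upper}) gives $H_\tau=1$ almost everywhere. By semicontinuity, $H_\tau\le1$ on all of $Y$.

Evaluating at a maximum point of $|g|$, we see that every non-zero homogeneous $g\in\mathfrak b_\lambda$ has degree at least $\lambda$. Hence
$$\#\{k\,|\,d_k<\lambda\}\le\ell(\lambda)\le\#\{k\,|\,\lambda_k<\lambda\}$$
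for all $\lambda$. This means that $\lambda_k\le d_k$.
\end{proof}

\section{Tangent cones of limit spaces}

\subsection{The spectrum}

We keep the notation of Section 5.

\begin{lem}\label{minimum}
There is $\Lambda\in\mathcal T$ such that $\Lambda_k\le d_k$ for all $d\in\mathcal T$ and all $k$.
\end{lem}

\begin{proof}
Fix an ultrafilter in the variable $T\to\infty$, and put $\Lambda_k(t)=\lim_T\sigma_k(t,T-t)$. The restriction $\mathcal H_t\to\mathcal H_T$ factors through $\mathcal H_{t+1}$, so $\Lambda_k(t)\ge\Lambda_k(t+1)$. Let $\Lambda_k=\lim_t\Lambda_k(t)$. Proposition \ref{compare} gives $\Lambda_k\le d_k$ on $\mathcal T$.

The averages of the point masses at $(\sigma_k(t,1))_k$, for $t<T$, converge to a probability measure $P$ on $\mathcal T$. By (\ref{horn}), $\sum_{k\le m}\Lambda_k\ge\int\sum_{k\le m}d_k\,dP$ for each $m$. So $d=\Lambda$ for $P$-almost every $d$, and in particular $\Lambda\in\mathcal T$.
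\end{proof}

\begin{lem}\label{local}
All spectra in some neighborhood of $\Lambda$ in $\mathcal T$ take their values in the additive semigroup $\Gamma$ generated by the $\Lambda_k$.
\end{lem}

\begin{proof}
Let $W_j$ be tangent cones with spectra $d^j\to\Lambda$, and let $W_0=\lim W_j$. The orthonormal bases $s_k^j$ converge to orthonormal homogeneous holomorphic functions $s_k^0$ of degrees $\Lambda_k$. By Proposition \ref{functions}, each element of $\cP(W_0)$ is a limit of bounded holomorphic functions on $B_2\subset W_j$. Since $d_k^j\ge\Lambda_k\to\infty$, their expansions have uniformly small tails on $B_1$. So the $s_k^0$ span $\cP(W_0)$.

Finitely many $s_k^0$, $k\ge2$, have no common zero on the link, so Lemma \ref{generate} applies uniformly in $j$. Hence there is $N$ such that $s_2^j,\dots,s_N^j$ generate $\cP(W_j)$, for $j=0$ and for large $j$. It suffices to show that $d_a^j=\Lambda_a$ for $a\le N$ and large $j$.

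Grade $S=\C[x_2,\dots,x_N]$ by $\deg x_a=\Lambda_a$, and let $\pi_j:S\to\cP(W_j)$ send $x_a$ to $s_a^j$. Fix a degree $e$. For large $j$, $\pi_j$ maps $S_e$ into the span of the $s_k^j$ with $\Lambda_k=e$. The matrix of this map converges to that of $\pi_0|_{S_e}$, which is onto. So the kernels converge. Thus a finite homogeneous generating set of $\ker\pi_0$ is a limit of homogeneous elements of $\ker\pi_j$. Let $I_j$ be the ideal which these elements generate.

For each fixed $e$ and large $j$, semicontinuity of rank gives $\dim(S/I_j)_e\le\dim\cP(W_0)_e$. Ideals generated by polynomials of prescribed degrees have only finitely many Hilbert functions, by generic freeness and Noetherian induction. So for large $j$ the inequality holds for all $e$ at once. Consequently
\begin{equation}\label{count}
\dim\pi_j(S_{\le\lambda})\le N_{W_0}(\lambda)\quad\text{for all }\lambda.
\end{equation}

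Fix such a $j$, and suppose that $d_a^j>\Lambda_a$ for some $a\le N$. Because $d^j\ge\Lambda$, the space $\pi_j(S_{\le\lambda})$ contains all elements of $\cP(W_j)$ of degree at most $\lambda$. Put $m=\lfloor\lambda/2d_a^j\rfloor$. The same space contains $(s_a^j)^mg$ whenever $g$ is homogeneous with $\lambda-md_a^j<\deg g\le\lambda-m\Lambda_a$. These products have degree greater than $\lambda$, and $\cP(W_j)$ is a domain. So
$$\dim\pi_j(S_{\le\lambda})\ge N_{W_j}(\lambda)+N_{W_j}(\lambda-m\Lambda_a)-N_{W_j}(\lambda-md_a^j).$$
By Proposition \ref{weyl}, the right-hand side is at least $(\theta/n!+c)\lambda^n$ for large $\lambda$, with $c>0$. Since $W_0$ also has density $\theta$, this contradicts (\ref{count}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part i) follows from Propositions \ref{functions} and \ref{weyl} and Lemma \ref{generate}. The space $\mathcal T$ is compact, connected and metrizable. If it had more than one point, every neighborhood of $\Lambda$ would contain a connected set with more than one point. Lemma \ref{local} excludes this, because $\Gamma$ is countable. This proves ii). By Lemma \ref{dilate}, the real dimension of the Euclidean factor is twice the multiplicity of $1$ in the spectrum, which gives iii).
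\end{proof}

\subsection{The topology}

Write $\omega_{FS}=\ddb\log|z|^2$ on projective space. The first lemma reduces Theorem \ref{example} to a construction of smooth metrics.

\begin{lem}\label{approx}
Let $0<t<\frac1{10}$, and let $\omega\in[\omega_{FS}]$ be a K\"ahler metric on $\PP^3$ with $\Ric(\omega)>t\omega$. Then $\omega$ is a Gromov-Hausdorff limit of conic K\"ahler-Einstein metrics in $[\omega_{FS}]$, with constant $t$ and smooth divisors.
\end{lem}

\begin{proof}
Put $\alpha=\Ric(\omega)-t\omega>0$. By [SZ] and Bertini's theorem, there are smooth surfaces $D_l$ of degree $l$ and functions $\psi_l\to0$ in $L^1$ with
$$\alpha+\ddb\psi_l=2\pi\,\frac{4-t}l\,[D_l].$$
By [DK, Theorem 0.2], $e^{-\psi_l}\to1$ in $L^q$ for every finite $q$. The $\omega$-plurisubharmonic functions $\varphi$ of mean zero form a compact convex subset of $L^1$, on which $e^{-t\varphi}$ is bounded in $L^8$. Send $\varphi$ to the solution $\varphi'$ of mean zero of
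$$(\omega+\ddb\varphi')^3=c\,e^{-t\varphi-\psi_l}\omega^3.$$
By Ko\l odziej's existence and stability theorems [Ko], this map is continuous for large $l$. It has a fixed point $\varphi_l$ by Schauder's theorem, and $\{\varphi_l\}$ is precompact in $C^0$. By [GP], $\omega_l=\omega+\ddb\varphi_l$ is a conic K\"ahler-Einstein metric with $\beta=1-(4-t)/l$. Any limit of the $\varphi_l$ is smooth [ST] and defines a solution of $\Ric(\omega')=t\omega'+\alpha$. This solution is unique, as $\alpha>0$ [B2]. So $\varphi_l\to0$ uniformly and $\omega_l^3/\omega^3\to1$ in $L^1$.

Since $\int\omega_l\wedge\omega^2=\int\omega^3$, the inequality of arithmetic and geometric means gives $\omega_l\to\omega$ in $L^1$. The Chern-Lu inequality, with a small multiple of $\psi_l$ as a barrier along $D_l$, gives $\omega\le C\omega_l$. An $\omega_l$-ball of radius $\eta$ therefore has $\omega$-diameter at most $C\eta$. For large $l$ it has volume at least $c\eta^6$ in both metrics. Apply the segment inequality [TW, Lemma 2.3] to two such balls, once for each metric. Take as integrand the largest relative excess of length in the other metric, which tends to zero in $L^1$. We obtain $|d_{\omega_l}-d_\omega|\le C\eta+o(1)$ uniformly.
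\end{proof}

Let $\eta=\omega_{FS}+\ddb\phi$ be a K\"ahler metric on $\PP^2$, and let $0<a<1$. The potential $r^2=(|z|^2e^\phi)^a$ defines a K\"ahler cone homeomorphic to $\C^3$. It has density $a^3$, and its Ricci form is the pull-back of $\Ric(\eta)-3a\eta$. The next lemma uses the degeneration of $\PP^2$ to $\PP(1,1,4)$, which was studied for conic metrics in [LiS].

\begin{lem}\label{family}
There are $a\in(0,1)$ and a smooth family $\phi_s$, $s\ge0$, with $\phi_0=0$, such that $\eta_s=\omega_{FS}+\ddb\phi_s$ is K\"ahler and $\Ric(\eta_s)>3a\eta_s$. As $s\to\infty$, the associated cones $W_s$ have a limit homeomorphic to $\C\times(\C^2/\pm1)$.
\end{lem}

\begin{proof}
Put $q=z_1^2+z_2^2+z_3^2$ and $\cosh y=|z|^2/|q|$. The level sets of $y$ are the $SO(3)$-orbits in $\PP^2$. Where $0<y<\infty$, the function $y$ is plurisubharmonic and $(\ddb y)^2=0$; see [St]. An invariant metric in $[\omega_{FS}]$ has potential $\log|q|+f(y)$, with $f$ even and $f'(\infty)=1$. Comparing with $f=\log\cosh y$, we see that its Ricci form is $\ddb g(y)$, where $g=-\log(f'f''/\sinh y)$. So $g''\ge cf''$ implies $\Ric\ge c\,\ddb f$.

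Fix a smooth function $G(P)$ on $(0,\infty)$ whose second derivative in $\log P$ is positive. Require $G=\sqrt P$ for $P\le1$, and $G=\frac32\log(1+P^2)+{\rm const}$ for large $P$. For $0<\epsilon\le\frac12$, put $P=\epsilon\cosh y$ and $g=G(P)$. Then $g-3\log\cosh y$ is smooth on $\PP^2$. By Yau's theorem there is a unique, hence invariant, metric in $[\omega_{FS}]$ with Ricci form $\ddb g$. It is given by
$$f'^2=T_\epsilon(P):=\int_\epsilon^Pe^{-G}\Big/\int_\epsilon^\infty e^{-G}.$$
For $P\le1$, both $g''$ and $f''$ are comparable to $\sqrt P$, since $T_\epsilon$ is comparable to $\epsilon(\cosh y-1)$. For $P\ge1$ we have $g''\ge cP^{-2}$ and $f''\le CP^{-2}$. So $\Ric\ge c\,\ddb f$, with $c>0$ independent of $\epsilon$.

Join the metric for $\epsilon=\frac12$ to $\omega_{FS}$ through metrics of positive Ricci curvature, by interpolating the Ricci forms. Then let $\epsilon\to0$ as $s\to\infty$. For small $a$, this gives a family with $\Ric(\eta_s)>3a\eta_s$.

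To find the limit, identify $\C^3$ with $X_\epsilon=\{q(z)=\epsilon w\}\subset\C^4$. Then $P=|z|^2/|w|$. Choosing the additive constant in $\phi_s$ suitably, we have $r^{2/a}=|w|e^{\hat f_\epsilon(P)}$, where
$$\hat f_\epsilon(1)=0,\qquad P\hat f_\epsilon'(P)=\big(T_\epsilon(P)/(1-\epsilon^2P^{-2})\big)^{1/2}.$$
Hence $r^{2/a}$ is uniformly comparable to $|z|^2+|w|$. Away from $z=0$ it converges smoothly to the corresponding function on $X_0=\{q=0\}=\C\times(\C^2/\pm1)$.

The function $\hat f_0$ is increasing and strictly convex in $\log P$. Near $P=0$ it is a smooth function of $\sqrt P$, and near $P=\infty$ the difference $\hat f_0-\log P$ is a smooth function of $P^{-2}$. In both cases the first derivative is positive. So the limit is an orbifold K\"ahler cone metric on $X_0$.

Let $W_\infty$ be a limit of the $W_s$. By the gradient estimate, $(z,w)$ converges to a continuous map $\pi:W_\infty\to X_0$. Smooth convergence gives a local isometry $\iota:X_0\setminus\{z=0\}\to W_\infty$ with $\pi\iota={\rm id}$. Its image has full measure, because $\{P\le\rho\}$ carries the fraction $T_\epsilon(\rho)\le C\rho$ of the volume of the link. So $\iota$ extends to a proper $1$-Lipschitz map from $X_0$ onto $W_\infty$. The identity $\pi\iota={\rm id}$ shows that it is a homeomorphism.
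\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
We vary the link slowly and use a radial correction to keep the Ricci curvature positive, as in [CN], [Ka] and [DZ].

On $\C^3\subset\PP^3$ put $x=\log|z|^2$. Describe a radial potential $u(x)$ by $\tau=u'\in(0,1)$ and $u''=\Theta(\tau)$. It defines a smooth metric in $[\omega_{FS}]$ when $\Theta$ is smooth, $\Theta(0)=\Theta(1)=0$ and $\Theta'(0)=-\Theta'(1)=1$. Its Ricci potential $v$ satisfies $v'=3-2\Theta/\tau-\Theta'$. Hence $\Theta(0)=0$, $\Theta'(0)\le1$ and $\Theta''\le-c$ imply $\Ric\ge c\omega$.

For $x\ll0$ take $u=e^F$, with $F(x)=ax+\sqrt{-x}$. Then $\Theta'(0)=a$, and $\Theta''=(\log u'')''/u''\to-\infty$ as $\tau\to0$. Extend $\Theta$ smoothly to $(0,1]$, with $\Theta(1)=0$, $\Theta'(1)=-1$ and $\Theta''\le-2c$ for some $c>0$. Since $a<1$, we can alter $\Theta$ on an arbitrarily short interval $[0,\tau_0]$ to make the metric smooth at the origin, keeping $\Theta''\le-c$.

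Let $\chi\ge0$ be smooth and supported in $(-2,-1)$, with maximum $1$. Given $k$, put $s(x)=k\chi(x/T)$. On $-2T\le x\le-T$ replace $u$ by
$$U=\exp F\big(x+\phi_{s(x)}([z])\big).$$
We check that this is a K\"ahler potential with $\Ric\ge c\omega$ when $T$ is large, depending on $k$. Use finitely many charts of the form $z=e^\zeta(1,w)$, with $w$ bounded. In these coordinates the Ricci potential is
$$v=-3F+E(w,s,s',s'',F',F''),$$
where $F$ and its derivatives are evaluated at $x+\phi_{s(x)}$. The function $E$ is smooth near the compact set where $s\le k$, $F'=a$ and $s'=s''=F''=0$. At those values the complex Hessian of $U$, divided by $U$, is that of the cone $W_s$, so it is positive. We have $s^{(j)}=O(T^{-j})$, $F''\sim-\frac14|x|^{-3/2}$ and $F^{(j)}=O(T^{1/2-j})$ for $j\ge2$. Therefore
$$v_{\zeta\bar\zeta}=\tfrac34|x|^{-3/2}+O(T^{-2}),\qquad v_{\zeta\bar w}=O(T^{-1}),$$
$$(v_{w\bar w})=\Ric(\eta_s)-3a\eta_s+o(1).$$
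So the Ricci form is at least a positive multiple of $T^{-3/2}$ in these coordinates. The form $\ddb U$ is exponentially small in $T$, and the inequality follows.

Choose such values $T=T_k$ with $T_{k+1}>3T_k$. Let $\omega_l$ be obtained by making the replacements for $k\le l$ and smoothing the origin inside $\{x<-3T_l\}$. These are smooth metrics in $[\omega_{FS}]$ with $\Ric\ge c\omega_l$. Let $(X,p)$ be a limit of $(\PP^3,\omega_l,0)$.

Fix $s\ge0$. For large $k$ choose $x_k\in[-2T_k,-T_k]$ with $s(x_k)=s$. Multiply $\omega_l$, $l\ge k$, by $e^{-F(x_k)}$, and dilate $z$ by $e^{-x_k/2}$. As $k\to\infty$ the metrics converge smoothly to $W_s$ on compact subsets of $\C^3\setminus\{0\}$, uniformly in $l$. By Stokes' theorem, the region $\{x\le x_k-R\}$ has rescaled volume at most $\Psi(1/R)$ for large $k$. By non-collapsing, each of its points is within $\Psi(1/R)$ of its boundary, and the boundary has diameter at most $\Psi(1/R)$. So $W_s$ is a tangent cone at $p$.

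The set of tangent cones is closed, so it contains both $W_0$ and $W_\infty$. The first is homeomorphic to $\C^3$. The second is homeomorphic to $\C\times(\C^2/\pm1)$, whose local homology at a singular point has torsion. Finally, fix $0<t<\min(c,\frac1{10})$. By Lemma \ref{approx}, we may replace each $\omega_l$ by a conic K\"ahler-Einstein metric at Gromov-Hausdorff distance less than $1/l$. This does not change $X$.
\end{proof}

\end{document}
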